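\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\sfd}{\mathsf d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cov}{Cov}

\title{Purely unrectifiable spaces with Riemannian Ricci\\
curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

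\begin{document}
\maketitle

\begin{abstract}
We show that the rectifiability theorem for $RCD(K,N)$ spaces has no
counterpart for $N=\infty$. For every $K\in\R$ we construct a compact
$RCD(K,\infty)$ space, which is a limit of closed Riemannian manifolds with
Ricci curvature at least $K$, in which every set of positive measure contains
an isometric copy of all sufficiently small dilates of any finite metric space
with strict triangle inequalities. Hence no set of positive measure has a
bi-Lipschitz chart in a Hilbert space, or in any Banach space of finite cotype.
At almost every point, every blow-up contains all separable metric spaces. A
variant of the construction has nonnegative curvature in the sense of
Alexandrov and no charts in Banach spaces of nontrivial type. Another one has
covering numbers whose growth is as close to polynomial as desired.
\end{abstract}

\tableofcontents

\section{Introduction}

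A lower bound on the Ricci curvature, together with an upper bound on the
dimension, forces a space to be Euclidean at small scales outside a null set.
Cheeger and Colding \cite{CC} proved this for limits of Riemannian manifolds.
For $RCD(K,N)$ spaces with $N<\infty$, Gigli, Mondino and Rajala \cite{GMR}
found a Euclidean tangent at almost every point. Mondino and Naber \cite{MN}
then proved rectifiability: almost all of the space is covered by countably
many sets which are $(1+\eps)$-bi-Lipschitz to subsets of Euclidean spaces.
Bru\`e and Semola \cite{BS} showed that the dimension of these charts is
constant. Rectifiability has since been obtained in some situations without the
Riemannian assumption, most recently by Li \cite{Li} for spaces with the
measure contraction property $MCP(K,N)$ under a finiteness assumption on the
$N$-dimensional density. All these results need $N<\infty$.

The $RCD(K,\infty)$ condition of Ambrosio, Gigli and Savar\'e \cite{AGS}
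involves no bound on the dimension. Its model examples are log-concave measures
on Hilbert spaces \cite{ASZ}. Its Sobolev space is always a Hilbert space, and
some fine properties survive the loss of the doubling condition, such as the
Lusin approximation of Sobolev functions by Lipschitz functions \cite{ABT}.
This raises the question of whether rectifiability survives too, once $\R^n$ is
replaced by a Hilbert space: can almost all of an $RCD(K,\infty)$ space be
covered by countably many sets which embed bi-Lipschitzly in $\ell^2$? As far
as we know, this question has not been answered. We answer it in the negative,
in a strong form.

For every $K\in\R$ we construct a compact $RCD(K,\infty)$ space $(X,\sfd,\mm)$
with the following properties (Theorem~\ref{thm:main} and
Corollaries~\ref{cor:unrect} and \ref{cor:tangent}).
\begin{itemize}
\item[(i)] It is a measured Gromov--Hausdorff limit of closed Riemannian
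manifolds with $\Ric\geq K$.
\item[(ii)] Let $\mm(E)>0$ and let $(F,\sfd_F)$ be a finite metric space whose
triangle inequalities are strict. Then $E$ contains an isometric copy of
$(F,r\sfd_F)$ for \emph{every} sufficiently small $r>0$.
\item[(iii)] No set of positive measure embeds bi-Lipschitzly in a Banach space
of finite cotype. This excludes Hilbert spaces, the spaces $L^p$ with
$1\leq p<\infty$, and all uniformly convex spaces.
\item[(iv)] At $\mm$-almost every point, \emph{every} blow-up, taken as an
ultralimit, contains an isometric copy of every separable metric space.
\end{itemize}
Property (ii) has the form of Steinhaus' classical theorem on subsets of $\R^n$
of positive measure, with arbitrary metric configurations in place of Euclidean
ones. It says that discarding part of the measure cannot restore any nontrivial
closed and scale invariant condition on the distances between finitely many
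points.

A lower bound on the sectional curvature does not restore rectifiability
either. We obtain a second $RCD(K,\infty)$ space, nonnegatively curved in the
sense of Alexandrov, in which (ii) holds for the snowflakes $(F,\sqrt{\sfd_F})$
and (iii) holds for Banach spaces of nontrivial type. Finally, (iii) is
compatible with any prescribed superpolynomial bound on the covering numbers
(Theorem~\ref{thm:entropy}).

The closest earlier results concern embeddings of whole spaces. Khot and Naor
\cite{KN} found flat tori whose distortion in $L^1$ tends to infinity with the
dimension. Andoni, Naor and Neiman \cite{ANN} embedded the snowflakes of all
finite metric spaces almost isometrically in a nonnegatively curved space; our
second example relies on their theorem. In finite dimension, Pan and Wei
\cite{PW} constructed Ricci limit spaces with a snowflaked singular set, which
is necessarily negligible. To disprove rectifiability one needs configurations
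that cannot be removed by deleting a part of the space, however large that part
is.

The construction is elementary and has three steps. First we show that every
finite metric space embeds, with an arbitrarily small error, in a sphere
carrying a metric of positive Ricci curvature. Here we use the well-known
device of warping with a sphere of large dimension, as in \cite{BB,Wei,Lott}.
Next we remove the error by multiplying with a round sphere, in which we place
an almost regular simplex. This way of correcting squared distances is borrowed
from the work of Frankl and R\"odl \cite{FR} in Euclidean Ramsey theory. It
also allows us to choose the exact copy at random, so that each of its points
has a bounded density. Finally we take an infinite product of rescaled copies
of these manifolds. A measurable set hardly depends on the late coordinates of
a product, and therefore it cannot avoid the random configurations placed in
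them.

Our method does not decide whether every $RCD(K,\infty)$ space is rectifiable
by subsets of a \emph{reflexive} Banach space, see Remark~\ref{rem:reflexive}.

\smallskip
In Section~\ref{sec:prel} we fix the notation and state the results that we
quote. Section~\ref{sec:finite} contains the finite-dimensional constructions,
and in Section~\ref{sec:main} we assemble the examples. The consequences for
rectifiability, blow-ups and covering numbers are drawn in
Section~\ref{sec:prop}.

\section{Preliminaries}\label{sec:prel}

\subsection{Finite metric spaces and embeddings}

For $k\geq2$ we denote by $\cD_k$ the set of symmetric $k\times k$ matrices $D$
with zero diagonal and positive off-diagonal entries such that
$D_{ab}<D_{ac}+D_{cb}$ whenever $a,b,c$ are distinct. It is an open cone in
$\R^{k(k-1)/2}$, on which we use the maximum norm. The distance matrix of any
metric space with $k$ points belongs to $\cD_k$ after a positive constant is
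added to its off-diagonal entries. We also consider the open subcone of
snowflakes
\[
\cS_k:=\big\{D\in\cD_k:\ (D_{ab}^2)_{a,b}\in\cD_k\big\},
\]
and we set $\cD:=\bigsqcup_k\cD_k$ and $\cS:=\bigsqcup_k\cS_k$. A \emph{copy}
of $D\in\cD_k$ in a metric space is a tuple $(z_1,\dots,z_k)$ of points with
$\sfd(z_a,z_b)=D_{ab}$ for all $a,b$.

The distortion of an injective map $f$ is $\Lip(f)\Lip(f^{-1})$. We call a
metric space $Y$ \emph{finitely universal} if all finite metric spaces embed in
$Y$ with uniformly bounded distortion.

\begin{definition}[Pure unrectifiability]
Let $Y$ be a metric space. A metric measure space is purely $Y$-unrectifiable
if none of its Borel subsets of positive measure admits a bi-Lipschitz
embedding in $Y$.
\end{definition}

We quote three results from the theory of metric embeddings. The last two are
needed only for the example with nonnegative sectional curvature.

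\begin{theorem}[Embedding theorems]\label{thm:quoted}
The following statements hold.
\begin{itemize}
\item[(a)] {\rm(\cite{Ribe}, \cite{MeN})} A Banach space of finite cotype is
not finitely universal.
\item[(b)] {\rm(\cite{ANN})} For every finite metric space $(F,\sfd_F)$ and
every $\eps>0$, the space $(F,\sqrt{\sfd_F})$ embeds with distortion at most
$1+\eps$ in the Wasserstein space $(\mathcal P_2(\R^3),W_2)$.
\item[(c)] {\rm(\cite{Laf})} There are finite connected graphs of uniformly
bounded degree, with vertex sets $V_n$ and $|V_n|\to\infty$, with the following
property. For every Banach space $Y$ of nontrivial type there is $C$ such that
\begin{equation}\label{eq:expander}
\frac1{|V_n|^2}\sum_{u,v\in V_n}\|f(u)-f(v)\|^2\leq
\frac C{|V_n|}\sum_{u\sim v}\|f(u)-f(v)\|^2
\end{equation}
for all $n$ and all $f:V_n\to Y$.
\end{itemize}
\end{theorem}

\subsection{$RCD(K,\infty)$ spaces and infinite products}

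We need only two facts about the $RCD(K,\infty)$ condition, both contained in
\cite{AGS}. First, a closed connected Riemannian manifold with $\Ric\geq K$,
endowed with its normalized volume, is an $RCD(K,\infty)$ space. Second, the
condition is stable under convergence in Sturm's distance $\mathbb D$. In
particular, let $\mm_n,\mm$ be probability measures on a compact metric space
$(X,\sfd)$ with $W_2(\mm_n,\mm)\to0$. If all the spaces
$(\operatorname{supp}\mm_n,\sfd,\mm_n)$ are $RCD(K,\infty)$, then so is
$(\operatorname{supp}\mm,\sfd,\mm)$.

All manifolds below are connected.

\begin{lemma}[Infinite products]\label{lem:product}
Let $M_j$, $j\in\N$, be closed Riemannian manifolds with $\Ric\geq K$,
distances $\sfd_j$ and normalized volumes $\nu_j$. Assume that
$\sum_j(\diam M_j)^2<\infty$ and set
\begin{equation}\label{eq:product}
X:=\prod_jM_j,\qquad \sfd^2(x,y):=\sum_j\sfd_j^2(x_j,y_j),\qquad
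\mm:=\bigotimes_j\nu_j .
\end{equation}
Then $(X,\sfd,\mm)$ is a compact geodesic $RCD(K,\infty)$ space with full
support. It is the measured Gromov--Hausdorff limit of the manifolds
$X_n:=M_1\times\dots\times M_n$, which have $\Ric\geq K$. If all $M_j$ have
nonnegative sectional curvature, then $X$ has nonnegative curvature in the
sense of Alexandrov.
\end{lemma}

\begin{proof}
Since $\tau_n^2:=\sum_{j>n}(\diam M_j)^2\to0$, the distance $\sfd$ induces the
product topology. Hence $X$ is compact and $\mm$ has full support. Embed $X_n$
isometrically in $X$ by freezing the remaining coordinates. The projection
$X\to X_n$ moves points by at most $\tau_n$ and sends $\mm$ to the normalized
volume $\mm_n$ of $X_n$. Thus both the Hausdorff distance from $X_n$ to $X$ and
$W_2(\mm_n,\mm)$ are at most $\tau_n$. The curvature bounds pass to finite
Riemannian products and then to the limit, and so does the geodesic property.
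\end{proof}

\section{Finite subsets of manifolds with positive Ricci curvature}
\label{sec:finite}

\subsection{Approximate copies}

Fix a smooth nondecreasing function $\chi:\R\to[0,1]$ which equals $0$ on
$(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. We begin with a standard fact in
which curvature plays no role.

\begin{lemma}\label{lem:sphere}
For every $D\in\cD_k$ and $\eps>0$ there are a smooth Riemannian metric $g$ on
$S^3$ and points $p_1,\dots,p_k$ such that
$D_{ab}\leq\sfd_g(p_a,p_b)\leq D_{ab}+\eps$ for all $a,b$.
\end{lemma}

\begin{proof}
The vectors $v_a:=(D_{a1},\dots,D_{ak})$ satisfy
$\|v_a-v_b\|_\infty=D_{ab}$. Choose points $p_a$ in general position in a chart
$\R^3\subset S^3$. For $a<b$ let $\alpha_{ab}:[0,1]\to S^3$ be the straight
segment from $p_a$ to $p_b$, so that two segments meet only at a common
endpoint. The formula
\[
\Phi(\alpha_{ab}(t)):=v_a+\chi(t)(v_b-v_a)
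\]
defines a map on the union of the segments which is constant near each $p_a$.
Using a partition of unity we extend it to a smooth map $\Phi:S^3\to\R^k$,
still constant near each $p_a$.

Call a scalar product $q$ on $T_pS^3$ \emph{admissible} if
\begin{align*}
q(v,v)&>\|d_p\Phi(v)\|_\infty^2&&\text{for all }v\neq0,\\
q(\alpha_{ab}'(t),\alpha_{ab}'(t))&<(D_{ab}\chi'(t)+\eps)^2
&&\text{whenever }p=\alpha_{ab}(t).
\end{align*}
Admissible scalar products exist at every point. At $p_a$ any sufficiently
small one will do, and off the segments any sufficiently large one. At an
interior point $p=\alpha_{ab}(t)$, write $v=s\alpha_{ab}'(t)+w$ with $w$ in a
fixed Euclidean complement, and put $c:=D_{ab}\chi'(t)$. Then
$\|d_p\Phi(v)\|_\infty\leq c|s|+C|w|$, so
$q(v,v):=(c+\eps/2)^2s^2+C'|w|^2$ is admissible for $C'$ large.

Admissibility is a convex condition on $q$. A smooth metric which is admissible
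at $p$ is admissible near $p$. A partition of unity therefore gives a metric
$g$ which is admissible everywhere. The first condition makes $\Phi$
$1$-Lipschitz, whence $\sfd_g(p_a,p_b)\geq D_{ab}$. The second shows that
$\alpha_{ab}$ has length at most $D_{ab}+\eps$.
\end{proof}

\begin{proposition}[Approximate copies]\label{prop:approx}
For every $D\in\cD_k$ and $\eps>0$ there are a closed Riemannian manifold $M$
with $\Ric>0$ and points $p_1,\dots,p_k\in M$ such that
$|\sfd_M(p_a,p_b)-D_{ab}|\leq\eps$ for all $a,b$.
\end{proposition}

\begin{proof}
Let $g$ and $p_a$ be given by Lemma~\ref{lem:sphere} and put
$\Delta_0:=\diam(S^3,g)$. Fix $R\geq4\Delta_0/\pi$ so large that
\begin{equation}\label{eq:R}
\big(1-\cos(\Delta_0/R)\big)\Delta_0\leq\eps .
\end{equation}
We write $g_{S^q}$ for the round metric of radius one.

\smallskip\noindent
\emph{Step 1: the metric.} For $s\in[0,1]$ let $h(s):=(1-s)R^2g_{S^3}+sg$. By
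compactness there is $\Lambda>0$ with $\partial_sh\geq-\Lambda h$. Put
$L:=\Lambda\sup\chi'$ and, for $\theta\in(0,\pi/2]$,
\[
s(\theta):=\chi\Big(1+\frac1L\log(\sqrt2\sin\theta)\Big),\qquad
g_\theta:=\sin^2\theta\;h(s(\theta)).
\]
Then $s=0$ near $\theta=0$, $s=1$ for $\theta\geq\pi/4$, and
$0\leq s'\leq\Lambda^{-1}\cot\theta$. Therefore
\begin{equation}\label{eq:expand}
\partial_\theta g_\theta\geq(2\cot\theta-\Lambda s')\,g_\theta
\geq\cot\theta\;g_\theta .
\end{equation}
For an integer $q\geq2$ consider the metric
\begin{equation}\label{eq:metric}
g_M:=R^2d\theta^2+g_\theta+R^2\cos^2\theta\;g_{S^q}
\qquad\text{on }(0,\pi/2)\times S^3\times S^q .
\end{equation}
It extends smoothly to the join $M=S^{q+4}$ of $S^3$ and $S^q$. Indeed, near
$\theta=0$ it is the round metric of radius $R$. For
$\varphi:=\pi/2-\theta\leq\pi/4$ it equals
\begin{equation}\label{eq:cap}
R^2\big(d\varphi^2+\sin^2\varphi\;g_{S^q}\big)+\cos^2\varphi\;g ,
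\end{equation}
which is a warped product over a round cap with a smooth positive warping
function.

\smallskip\noindent
\emph{Step 2: the Ricci curvature.} The metric $g_B:=R^2d\theta^2+g_\theta$ is
smooth on the closed $4$-ball $B$ with polar coordinate $\theta\in[0,\pi/2]$.
Hence $\Ric_B\geq-Cg_B$, with $C$ independent of $q$. The metric
\eqref{eq:metric} is the warped product $g_B+w^2g_{S^q}$ with $w:=R\cos\theta$.
Using the arclength $t=R\theta$ and \eqref{eq:expand} we find
\begin{equation}\label{eq:hess}
\Hess w=w_{tt}\,dt^2+\frac{w_t}2\,\partial_tg_\theta
=-\frac w{R^2}\,dt^2-\frac{\sin\theta}{2R}\,\partial_\theta g_\theta
\leq-\frac w{2R^2}\,g_B .
\end{equation}
In particular $\Delta_Bw\leq0$. Moreover $1-|\nabla w|^2=w^2/R^2$. Let $U$ be
tangent to $B$ and $V$ tangent to $S^q$. The formulas for a warped product
\cite[9.106]{Besse} give $\Ric_M(U,V)=0$ and
\begin{align*}
\Ric_M(U,U)&=\Ric_B(U,U)-\frac qw\Hess w(U,U)
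\geq\Big(\frac q{2R^2}-C\Big)|U|^2,\\
\Ric_M(V,V)&=\Big((q-1)\frac{1-|\nabla w|^2}{w^2}-\frac{\Delta_Bw}w\Big)|V|^2
\geq\frac{q-1}{R^2}\,|V|^2 .
\end{align*}
For $q>2CR^2$ this is a uniform positive lower bound on a dense subset of $M$,
and by continuity it holds on all of $M$.

\smallskip\noindent
\emph{Step 3: the distances.} Regard the $p_a$ as points of the submanifold
$\{\varphi=0\}$, whose induced metric is $g$. Then
$\sfd_M(p_a,p_b)\leq\sfd_g(p_a,p_b)\leq\Delta_0$. A minimizing geodesic of $M$
from $p_a$ to $p_b$ thus stays in $\{\varphi\leq\Delta_0/R\}$. There the metric
is \eqref{eq:cap}, and projecting the geodesic to $S^3$ we get
\[
\sfd_M(p_a,p_b)\geq\cos(\Delta_0/R)\,\sfd_g(p_a,p_b).
\]
We conclude by \eqref{eq:R} and Lemma~\ref{lem:sphere}.
\end{proof}

\begin{proposition}[Approximate copies of snowflakes]\label{prop:snow}
If $D\in\cS_k$, the manifold $M$ in Proposition~\ref{prop:approx} can be chosen
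to have also nonnegative sectional curvature.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:quoted}(b) and a dilation of $\R^3$, there are
$\mu_1,\dots,\mu_k\in\mathcal P_2(\R^3)$ with
$|W_2(\mu_a,\mu_b)-D_{ab}|<\eps/3$. By density we may assume that each $\mu_a$
is an average of $n$ Dirac masses, for a common $n\geq2$. Let
$u_a\in(\R^3)^n$ be the list of their positions, divided by $\sqrt n$. The
symmetric group $\Sigma_n$ acts on $(\R^3)^n$ by permuting the factors, and
\[
W_2(\mu_a,\mu_b)=\min_{\sigma\in\Sigma_n}|u_a-\sigma u_b| .
\]
Let $S$ be the round sphere of radius $R$ in $(\R^3)^n\times\R$, and let
$\hat u_a\in S$ be the image of $u_a$ under the exponential map at the pole
$(0,R)$. This map is $\Sigma_n$-equivariant. For $R$ large,
$\sfd_S(\hat u_a,\sigma\hat u_b)$ differs from $|u_a-\sigma u_b|$ by less than
$\eps/3$ for all $a,b,\sigma$.

Endow $H:=SO(n+1)$ with a bi-invariant metric of diameter less than $\eps/3$.
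It has nonnegative sectional curvature and positive Ricci curvature. The group
$\Sigma_n\subset O(n)\subset H$ acts freely on $H$ by left translations. So
$M:=(S\times H)/\Sigma_n$ is a closed manifold locally isometric to
$S\times H$, and it has the required curvature. For $p_a:=[\hat u_a,1]$ we have
\[
\sfd_M^2(p_a,p_b)=\min_{\sigma\in\Sigma_n}
\big(\sfd_S^2(\hat u_a,\sigma\hat u_b)+\sfd_H^2(1,\sigma)\big),
\]
and therefore $|\sfd_M(p_a,p_b)-D_{ab}|\leq\eps$.
\end{proof}

\subsection{Random exact copies}

\begin{proposition}[Exact copies with bounded densities]\label{prop:exact}
Let $D^0\in\cD_k$. There are an open neighbourhood $\cU\subset\cD_k$ of $D^0$,
a closed Riemannian manifold $N$ with $\Ric>0$ and normalized volume $\nu$, a
nonempty open set $O\subset N$ and a constant $A$ such that, for every
$D\in\cU$:
\begin{itemize}
\item[(a)] there is a probability measure on $N^k$, concentrated on copies of
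$D$, whose $k$ marginals are all at most $A\nu$;
\item[(b)] every point of $O$ is the first point of a copy of $D$.
\end{itemize}
If $D^0\in\cS_k$, then $N$ can be chosen with nonnegative sectional curvature.
\end{proposition}

\begin{proof}
Choose $\delta\in(0,1)$ so small that the numbers
\[
D'_{ab}:=\sqrt{(D^0_{ab})^2-\delta^2},\qquad a\neq b,
\]
define an element $D'$ of $\cD_k$, and of $\cS_k$ if $D^0\in\cS_k$.

The $k\times k$ matrix with diagonal entries $1$ and off-diagonal entries
$\cos\delta$ is positive definite. Hence there is $\eta\in(0,\delta)$ such that
$(\cos e_{ab})_{a,b}$ is positive definite for every symmetric matrix $e$ with
\begin{equation}\label{eq:simplex}
e_{aa}=0,\qquad |e_{ab}-\delta|<\eta\quad\text{for }a\neq b .
\end{equation}
The columns $s_1(e),\dots,s_k(e)$ of its positive square root are unit vectors
of $\R^k\subset\R^{k+1}$. They depend continuously on $e$, and their distances
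in the round sphere $S^k$ are the numbers $e_{ab}$.

By continuity there is $\eps>0$ with the following property. If
$|D-D^0|<\eps$ and $|T-D'|\leq3\eps$, then
$e_{ab}:=(D_{ab}^2-T_{ab}^2)^{1/2}$ is well defined and satisfies
\eqref{eq:simplex}. Let $M$ and $p_a$ be given by
Proposition~\ref{prop:approx} for $D'$ and $\eps$, or by
Proposition~\ref{prop:snow} if $D^0\in\cS_k$. Let $B_a\subset M$ be the open
ball of radius $\eps$ about $p_a$, and set
\[
\cU:=\{D\in\cD_k:\ |D-D^0|<\eps\},\qquad N:=M\times S^k,\qquad
O:=B_1\times S^k .
\]
Fix $D\in\cU$. For $y=(y_1,\dots,y_k)\in B_1\times\dots\times B_k$ the matrix
\[
e_{ab}(y):=\sqrt{D_{ab}^2-\sfd_M^2(y_a,y_b)}
\]
satisfies \eqref{eq:simplex}. Thus for every $Q\in SO(k+1)$ the points
\[
z_a:=\big(y_a,\,Q\,s_a(e(y))\big)\in N,\qquad a=1,\dots,k,
\]
form a copy of $D$. Since $y_1\in B_1$ is arbitrary and $SO(k+1)$ acts
transitively on $S^k$, this proves (b).

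For (a), let $y_1,\dots,y_k,Q$ be independent, with $y_a$ uniformly distributed
in $B_a$ and $Q$ distributed according to the Haar measure. Conditionally on
$y$, the point $Qs_a(e(y))$ is uniformly distributed in $S^k$. So $z_a$ is
uniformly distributed in $B_a\times S^k$, and we can take
$A:=\max_a\operatorname{vol}(M)/\operatorname{vol}(B_a)$, which does not depend
on $D$.
\end{proof}

\section{Construction of the examples}\label{sec:main}

The next lemma transfers a random configuration from a single factor of a
product to a given set of positive measure.

\begin{lemma}[Configurations in late coordinates]\label{lem:late}
Let $(X,\sfd,\mm)$ be a product as in \eqref{eq:product}, let $E\subset X$ be a
Borel set with $\mm(E)>0$, and let $k\geq2$, $A\geq1$. There is a finite set of
indices $J$ with the following property. Suppose that $j\notin J$, that
$D\in\cD_k$, and that some probability measure $\pi$ on $M_j^k$ is concentrated
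on copies of $D$ and has all its marginals at most $A\nu_j$. Then $E$ contains
a copy of $D$.
\end{lemma}

\begin{proof}
Choose a Borel set $E'$, depending only on the coordinates in a finite set $J$,
such that
\[
(kA+1)\,\mm(E\triangle E')<\mm(E).
\]
Let $j\notin J$. Let $x$ have law $\mm$, and let $(z_1,\dots,z_k)$ have law
$\pi$ and be independent of $x$. Define $x^{(a)}$ by replacing the $j$-th
coordinate of $x$ with $z_a$. Then $(x^{(1)},\dots,x^{(k)})$ is almost surely a
copy of $D$, and the law of each $x^{(a)}$ is at most $A\mm$. If $x\in E'$,
then all the points $x^{(a)}$ belong to $E'$, because $j\notin J$. Hence
\[
\mathbb P\big(x^{(a)}\in E\text{ for all }a\big)
\geq\mm(E')-kA\,\mm(E'\setminus E)
\geq\mm(E)-(kA+1)\,\mm(E\triangle E')>0 .\qedhere
\]
\end{proof}

\begin{theorem}[Universality of sets of positive measure]\label{thm:main}
For every $K\in\R$ there is a compact geodesic $RCD(K,\infty)$ space
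$(X,\sfd,\mm)$, with $\mm$ a probability measure of full support, such that:
\begin{itemize}
\item[(i)] $X$ is a measured Gromov--Hausdorff limit of closed Riemannian
manifolds with $\Ric\geq K$.
\item[(ii)] For every Borel set $E$ with $\mm(E)>0$ and every $D\in\cD$ there
is $r_0>0$ such that $E$ contains a copy of $rD$ for all $r\in(0,r_0)$.
\item[(iii)] There is a Borel set $G$ with $\mm(G)=1$ such that, for every
$x\in G$ and $D\in\cD$, the point $x$ is the first point of a copy of $rD$ in
$X$ for all sufficiently small $r>0$.
\end{itemize}
There is also such a space $(X',\sfd',\mm')$ which has nonnegative curvature in
the sense of Alexandrov and satisfies {\rm(i)}, {\rm(ii)}, {\rm(iii)} with
$\cS$ in place of $\cD$.
\end{theorem}

\begin{proof}
The neighbourhoods provided by Proposition~\ref{prop:exact} cover $\cD$.
Extract a countable subcover $(\cU_i)_{i\geq1}$, and let $N_i$, $\nu_i$, $O_i$,
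$A_i$ be the corresponding data. Let $\kappa_i>0$ be a lower bound for the
Ricci curvature of $N_i$. Choose integers $\ell_i\geq1$ such that
\[
\ell_i^2\kappa_i\geq K,\qquad
(\diam N_i)^2\sum_{\ell\geq\ell_i}\frac1{\ell^2}\leq2^{-i}.
\]
For every integer $\ell\geq\ell_i$ let $M_{i,\ell}$ be the manifold $N_i$ with
its distance divided by $\ell$. These manifolds have $\Ric\geq K$, and the sum
of their squared diameters is at most $1$. We let $(X,\sfd,\mm)$ be their
product \eqref{eq:product}. By Lemma~\ref{lem:product} it is a compact geodesic
$RCD(K,\infty)$ space satisfying (i).

\smallskip\noindent
(ii) Let $D\in\cU_i\subset\cD_k$, and let $J$ be given by Lemma~\ref{lem:late}
for $E$, $k$ and $A_i$. Put $\ell:=\lceil1/r\rceil$. As $r\downarrow0$ we have
$\ell\to\infty$ and $r\ell\to1$. So for all small $r$
\[
\ell\geq\ell_i,\qquad(i,\ell)\notin J,\qquad r\ell D\in\cU_i .
\]
Proposition~\ref{prop:exact}(a) gives a probability measure on copies of
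$r\ell D$ in $N_i$ with marginals at most $A_i\nu_i$. These are copies of $rD$
in $M_{i,\ell}$, and Lemma~\ref{lem:late} applies.

\smallskip\noindent
(iii) For $x\in X$ put $I_i(x):=\{\ell\geq\ell_i:\ x_{i,\ell}\in O_i\}$. Let
$G$ be the set of points $x$ such that, for every $i$, the set $I_i(x)$ has
asymptotic density $\nu_i(O_i)$ in $\N$. By the strong law of large numbers
$\mm(G)=1$.

Let $x\in G$ and $D\in\cU_i$, and choose $\sigma>0$ such that $tD\in\cU_i$ for
$t\in[1,1+\sigma]$. Since $I_i(x)$ has a positive density, for all small $r$ it
contains some $\ell\in[1/r,(1+\sigma)/r]$. By
Proposition~\ref{prop:exact}(b), $x_{i,\ell}$ is the first point of a copy of
$r\ell D$ in $N_i$. Keeping all the other coordinates of $x$ fixed, we obtain a
copy of $rD$ in $X$ whose first point is $x$.

\smallskip
To obtain $X'$, cover only $\cS$ and use the manifolds of nonnegative sectional
curvature given by Proposition~\ref{prop:exact}. The proof is unchanged, and
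the Alexandrov bound follows from Lemma~\ref{lem:product}.
\end{proof}

\begin{remark}[Strict triangle inequalities]
The restriction to $\cD$ cannot be dropped for our space, since $X$ contains no
tripod. Suppose that $o$ is a midpoint of $x$ and $y$, and also of $x$ and $z$.
In an $\ell^2$-product the same is then true in each coordinate. Geodesics of a
Riemannian manifold do not branch, so $y_j=z_j$ for all $j$, that is, $y=z$.
\end{remark}

\section{Properties of the examples}\label{sec:prop}

\subsection{Failure of rectifiability}

\begin{corollary}[Pure unrectifiability]\label{cor:unrect}
The space $X$ of Theorem~\ref{thm:main} is purely $Y$-unrectifiable for every
metric space $Y$ which is not finitely universal, in particular for every
Banach space of finite cotype. The space $X'$ is purely $Y$-unrectifiable for
every Banach space $Y$ of nontrivial type.
\end{corollary}

\begin{proof}
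Suppose that $E\subset X$ has positive measure and embeds in $Y$ with
distortion $L$. By Theorem~\ref{thm:main}(ii), every $D\in\cD$ embeds in $Y$
with distortion at most $L$. By approximation, every finite metric space embeds
with distortion at most $2L$. Hence $Y$ is finitely universal, and
Theorem~\ref{thm:quoted}(a) gives the statement about cotype.

Suppose now that a subset of $X'$ of positive measure embeds with distortion
$L$ in a Banach space $Y$ of nontrivial type. Let $\rho_n$ be the graph
distance on the set $V_n$ of Theorem~\ref{thm:quoted}(c), and let $b$ bound the
degrees. The numbers $D_{uv}:=(\rho_n(u,v)+1)^{1/2}$, $u\neq v$, define an
element of $\cS$. So there is $f:V_n\to Y$ with
\[
D_{uv}\leq\|f(u)-f(v)\|\leq LD_{uv}.
\]
By \eqref{eq:expander}, the average of $\rho_n$ over $V_n\times V_n$ is at most
$2CbL^2$. But a ball of radius $t$ contains at most $(b+1)^t$ vertices, so this
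average tends to infinity with $|V_n|$, a contradiction.
\end{proof}

\begin{remark}[Reflexive targets]\label{rem:reflexive}
Every closed Riemannian manifold embeds with distortion at most $2$ in some
$\ell^n_\infty$, see \cite{KK}. Applying this to each factor, we see that $X$
embeds bi-Lipschitzly in an $\ell^2$-sum of finite-dimensional spaces, which is
reflexive. So for our examples finite cotype cannot be replaced by reflexivity
in Corollary~\ref{cor:unrect}. We do not know whether every $RCD(K,\infty)$
space can be covered, up to a null set, by countably many sets which embed
bi-Lipschitzly in a reflexive space.
\end{remark}

\subsection{Blow-ups}

Without a doubling condition, rescalings need not subconverge in the pointed
Gromov--Hausdorff sense. By a \emph{blow-up} of $X$ at $x$ we therefore mean
the ultralimit of the pointed spaces $(X,r_n^{-1}\sfd,x)$ along a nonprincipal
ultrafilter, where $r_n\to0$. It is a complete metric space.

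\begin{corollary}[Universal blow-ups]\label{cor:tangent}
Let $X$ and $G$ be as in Theorem~\ref{thm:main}. Every blow-up of $X$ at a
point of $G$ contains an isometric copy of every separable metric space. In
particular, none of these blow-ups embeds bi-Lipschitzly in a Hilbert space.
\end{corollary}

\begin{proof}
It suffices to consider an infinite separable space $(Z,\sfd_Z)$. Let
$(z_a)_{a\geq1}$ be a dense sequence of distinct points, and define
$D^k\in\cD_k$ by $D^k_{ab}:=\sfd_Z(z_a,z_b)+1/k$ for $a\neq b$. Let $x\in G$
and $r_n\to0$. By Theorem~\ref{thm:main}(iii) we can choose $k(n)\to\infty$ so
slowly that, for all large $n$, there is a copy $(x^n_1,\dots,x^n_{k(n)})$ of
$r_nD^{k(n)}$ with $x^n_1=x$. For fixed $a,b$ we have
\[
r_n^{-1}\sfd(x^n_a,x^n_b)\to\sfd_Z(z_a,z_b).
\]
So $z_a\mapsto(x_a^n)_n$ is an isometric embedding in the ultralimit. It
extends to $Z$ by completeness. The last statement follows from
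Theorem~\ref{thm:quoted}(a).
\end{proof}

\subsection{Covering numbers}

Let $\Cov(X,r)$ be the least number of closed balls of radius $r$ which cover
$X$. For a compact $RCD(K,N)$ space with $N<\infty$, the Bishop--Gromov
inequality gives $\Cov(X,r)\leq Cr^{-N}$ for $r\leq1$. No superpolynomial bound
is enough for rectifiability.

\begin{theorem}[Almost polynomial covering numbers]\label{thm:entropy}
Let $K\in\R$ and let $\omega:(0,1)\to(0,\infty)$ satisfy $\omega(r)\to\infty$
as $r\downarrow0$. There is a compact $RCD(K,\infty)$ space $X$ such that
$\Cov(X,r)\leq r^{-\omega(r)}$ for all small $r$, and which is purely
$Y$-unrectifiable for every metric space $Y$ that is not finitely universal.
\end{theorem}

\begin{proof}
Keep the data $\cU_i$, $N_i$, $A_i$, $\kappa_i$ from the proof of
Theorem~\ref{thm:main}. Let $(i_n)$ be a sequence which takes every index
infinitely often. The factor $M_n$ will be $N_{i_n}$ with its distance
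multiplied by some $\lambda_n\in(0,1]$. We choose $\lambda_n$ and an auxiliary
radius $r_n$ by induction, starting from $r_0:=1$.

Suppose that $M_1,\dots,M_{n-1}$ have been chosen. The covering numbers of the
closed manifold
\[
P_n:=M_1\times\dots\times M_{n-1}\times N_{i_n}
\]
grow polynomially. So there is $r_n\in(0,r_{n-1}/2]$ such that
$\Cov(P_n,r/2)\leq r^{-\omega(r)}$ for $r\leq r_n$. Choose $\lambda_n\in(0,1]$
with
\[
\lambda_n\diam N_{i_n}\leq r_n/4,\qquad\lambda_n^{-2}\kappa_{i_n}\geq K .
\]
By Lemma~\ref{lem:product}, the product $X$ of the $M_n$ is a compact
$RCD(K,\infty)$ space.

Let $r\in(r_{n+1},r_n]$. The product of the factors beyond the $n$-th has
diameter at most $\sum_{j>n}r_j/4\leq r_{n+1}/2<r/2$. Since $\lambda_n\leq1$,
\[
\Cov(X,r)\leq\Cov(M_1\times\dots\times M_n,r/2)\leq\Cov(P_n,r/2)
\leq r^{-\omega(r)} .
\]

Finally let $\mm(E)>0$ and $D\in\cU_i$. By Proposition~\ref{prop:exact}(a) and
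Lemma~\ref{lem:late}, $E$ contains a copy of $\lambda_nD$ for every large $n$
with $i_n=i$. Thus $E$ contains a copy of some dilate of every $D\in\cD$, which
is all that the proof of Corollary~\ref{cor:unrect} uses.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABT} L.~Ambrosio, E.~Bru\`e, D.~Trevisan, \emph{Lusin-type
approximation of Sobolev by Lipschitz functions, in Gaussian and
$RCD(K,\infty)$ spaces}, Adv. Math. 339 (2018).

\bibitem{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces
with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem{ASZ} L.~Ambrosio, G.~Savar\'e, L.~Zambotti, \emph{Existence and
stability for Fokker--Planck equations with log-concave reference measure},
Probab. Theory Related Fields 145 (2009).

\bibitem{ANN} A.~Andoni, A.~Naor, O.~Neiman, \emph{Snowflake universality of
Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

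\bibitem{BB} L.~B\'erard-Bergery, \emph{Quelques exemples de vari\'et\'es
riemanniennes compl\`etes non compactes \`a courbure de Ricci positive},
C. R. Acad. Sci. Paris 302 (1986).

\bibitem{Besse} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BS} E.~Bru\`e, D.~Semola, \emph{Constancy of the dimension for
$RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math.
73 (2020).

\bibitem{CC} J.~Cheeger, T.~H.~Colding, \emph{On the structure of spaces with
Ricci curvature bounded below. I, III}, J. Differential Geom. 46 (1997) and
54 (2000).

\bibitem{FR} P.~Frankl, V.~R\"odl, \emph{A partition property of simplices in
Euclidean space}, J. Amer. Math. Soc. 3 (1990).

\bibitem{GMR} N.~Gigli, A.~Mondino, T.~Rajala, \emph{Euclidean spaces as weak
tangents of infinitesimally Hilbertian metric measure spaces with Ricci
curvature bounded below}, J. Reine Angew. Math. 705 (2015).

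\bibitem{KK} K.~U.~Katz, M.~G.~Katz, \emph{Bi-Lipschitz approximation by
finite-dimensional imbeddings}, Geom. Dedicata 150 (2011).

\bibitem{KN} S.~Khot, A.~Naor, \emph{Nonembeddability theorems via Fourier
analysis}, Math. Ann. 334 (2006).

\bibitem{Laf} V.~Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee banachique et
transformation de Fourier rapide}, J. Topol. Anal. 1 (2009).

\bibitem{Li} S.~Li, \emph{The measure contraction property and rectifiability},
arXiv:2610.39083 (2026).

\bibitem{Lott} J.~Lott, \emph{Some geometric properties of the
Bakry--\'Emery--Ricci tensor}, Comment. Math. Helv. 78 (2003).

\bibitem{MeN} M.~Mendel, A.~Naor, \emph{Metric cotype}, Ann. of Math. 168
(2008).

\bibitem{MN} A.~Mondino, A.~Naber, \emph{Structure theory of metric measure
spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem{PW} J.~Pan, G.~Wei, \emph{Examples of Ricci limit spaces with
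non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).

\bibitem{Ribe} M.~Ribe, \emph{On uniformly homeomorphic normed spaces},
Ark. Mat. 14 (1976).

\bibitem{Wei} G.~Wei, \emph{Examples of complete manifolds of positive Ricci
curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. 19 (1988).

\end{thebibliography}
\end{document}
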